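\documentclass[reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\Eo}{\mathbf{E}_0}
\newcommand{\Es}{\mathbf{E}_*}
\newcommand{\lo}{\mathrm{lo}}
\newcommand{\hi}{\mathrm{hi}}
\newcommand{\ep}{\epsilon}
\newcommand{\wh}{\widehat}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title[Zeros of entire functions]{An extremal problem for the zeros\\ of entire functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the least value of $\limsup N(r,0,f)/T(r,f)$ among entire functions of order $q+\alpha$, when $\alpha$ lies in a compact subset of $(0,1)$ and the integer $q$ is large. It is the value conjectured by R.~Nevanlinna. Nothing is assumed about the arguments of the zeros or the regularity of their growth. As an application we obtain the sharp bound for the sum of the deficiencies of an entire function of any of these orders.
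\end{abstract}

\maketitle

\section{Introduction}

An entire function of finite order $\rho\notin\Z$ has infinitely many zeros. The extremal problem studied here asks how sparse they can be in comparison with the growth of the function. In the usual notation of value distribution theory \cite{H}, we seek the least value of
\[
\Lambda(f)=\limsup_{r\to\infty}\frac{N(r,0,f)}{T(r,f)}
\]
for a given $\rho$. Write $\rho=q+\alpha$ with $q\in\Z$ and $0<\alpha<1$, and let $E_q$ be the Weierstrass primary factor. For the Lindel\"of function $f_\rho(z)=\prod_{n\ge1}E_q(zn^{-1/\rho})$ the ratio is known to converge to
\begin{equation}\label{conj}
\Lambda_\rho=\begin{cases}\sin\pi\alpha/(q+\sin\pi\alpha)&\text{if }\alpha\le\frac12,\\ \sin\pi\alpha/(q+1)&\text{if }\alpha\ge\frac12.\end{cases}
\end{equation}
R.~Nevanlinna \cite{N} conjectured that $\Lambda(f)\ge\Lambda_\rho$ always, even for meromorphic functions if poles are counted along with zeros. A companion problem, which goes back to Pfluger \cite{P}, asks for the largest sum of deficiencies of an entire function of order $\rho$. The answer expected by Edrei and Fuchs is again given by $f_\rho$; see \cite[Problem 1.7]{HL}.

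Edrei and Fuchs \cite{EF} proved Nevanlinna's conjecture for $\rho<1$. For $\rho>1$ it was proved by Hellerstein and Williamson \cite{HW} for entire functions with zeros on a ray, and other restricted classes were studied by Ozawa \cite{O}. Miles \cite{M} proved it for meromorphic functions of order slightly greater than $1$ whose counting function is asymptotic to $cr^\rho$. Without such hypotheses, the best published bound that we know for $\rho>1$ is that of Miles and Shea \cite{MS}, which is about $0.9\,\Lambda_\rho$ for large $\rho$. A survey is given in \cite{EL}. We prove the following.

\begin{theorem}\label{main}
For each $\sigma\in(0,\frac12)$ there is an integer $q_0$ with the following property. Let $f$ be an entire function of order $\rho=q+\alpha$, where $q\ge q_0$ and $\sigma\le\alpha\le1-\sigma$.
\begin{itemize}
\item[(i)] We have $\Lambda(f)\ge\Lambda_\rho$.
\item[(ii)] We have $\sum_{a\in\C}\delta(a,f)\le1-\Lambda_\rho$.
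\item[(iii)] Both inequalities are equalities for $f=f_\rho$.
\end{itemize}
\end{theorem}

Thus both problems are solved for entire functions of every fixed fractional part, including $\alpha=\frac12$, once $q$ is large. In particular they are solved for a set of orders of density one. We do not treat functions with poles, small orders, or orders extremely close to an integer, and we have not computed $q_0$.

One step of our proof resembles a construction of Carneiro and Vaaler \cite{CV}. They obtain sharp one-sided approximations, among them one for $\log|x|$, by superposing those found in \cite{GV} for $e^{-\lambda|x|}$. Nothing is lost in the superposition, because all components touch on the same arithmetic progression. We work in the angular variable $y$. After a Fourier transform in $\log|z|$, the function $\log E_q$ is a superposition of exponentials $e^{(i-\omega)y}$. We interpolate each of them on $2q$ equally spaced rays which do not depend on $\omega$. Superposing gives a majorant of $\bigl|\log|f|\bigr|$ that involves only values on these rays and is exact for $f_\rho$. Its integral is then bounded by a Hermitian form. The use of Fourier coefficients and quadratic bounds in this problem is due to Miles and Shea \cite{MS}.

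Section 2 reformulates the problem on a cylinder. Section 3 controls the radial distribution of the zeros and the cost of moving them onto rays. The Hermitian form is estimated in section 4, the majorant is constructed in section 5, and the proof is completed in section 6.

\section{Fourier expansions}

Fix $\sigma$. The positive constants $C,c$ depend only on $\sigma$ and on any subscripts shown. We assume that $q$ is large, and $o(1)$ refers to $q\to\infty$, uniformly in $\alpha$ and in the measure $\mu$ below. Put
\[
Y=\R/2\pi\rho\Z,\qquad A=1/\sin\pi\alpha,\qquad \ell=\pi\rho/q,\qquad L=\rho^{4/5}.
\]
For $y\in Y$, $|y|$ is the distance to $0$. To an integer $m$ we attach
\[
\xi=m/\rho,\qquad \tau=1-\xi,\qquad\text{so that}\quad|\tau|\ge\sigma/\rho .
\]
We write $\wh F(\omega)=\int F(x)e^{-i\omega x}dx$, and absorb the factor $1/2\pi$ into $d\omega$. Let $e_\tau$ be the function with transform $(\tau+i\omega)^{-1}$. Its modulus is $e^{-|\tau t|}$ for $\tau t>0$ and zero otherwise. Let $P_s$ be the Poisson kernel of the half plane, $\cM$ the uncentered maximal operator, and $\|\cdot\|$ the norm of $L^2(\R)$.

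For $0<y<2\pi\rho$ let $K(t,y)=\pi^{-1}e^{-t}\log E_q(v)$, where $v=e^{(t+iy)/\rho}$ and the logarithm vanishes at $v=0$. Then $(\partial_t+1)K=e^{-t}v^q/\pi\rho(1-v^{-1})$, and so
\begin{equation}\label{K}
K=\frac1{\pi\rho}\sum_{m\in\Z}(e_1*e_\tau)(t)e^{i\xi y},\qquad
\wh K(\omega,y)=\frac{-2i\,e^{(i-\omega)y}}{(1+i\omega)(1-e^{2\pi i\alpha-2\pi\rho\omega})}.
\end{equation}
Hence $K(t,-y)=\overline{K(t,y)}$, the function $K$ jumps by $-2ie_1(t)$ at $y=0$, and
\begin{equation}\label{Kb}
|\wh K(\omega,y)|\le\frac{Ce^{-|\omega||y|}}{1+|\omega|},\qquad \int_Y|K(t,y)|\,dy\le C\rho\,h(t),
\end{equation}
where $h(t)=\rho^{-1}\log\bigl(2+\rho/(1+|t|)\bigr)e^{-\sigma|t|/\rho}$. The Lindel\"of function corresponds to
\[
W(y)=\wh K(0,y)=Ae^{i(y-\pi\alpha)},\qquad M_0=\int_Y|\Re W|\,dy=\frac4{\Lambda_\rho}-2\asymp\rho .
\]

Fix a smooth $\varphi:\R\to[0,1]$ that equals $1$ on $[-\frac18,\frac18]$ and vanishes off $[-\frac14,\frac14]$. Inserting $\varphi(\tau)$ in the series \eqref{K} defines $K^\lo$, whose coefficients are $O(\rho^{-1}e^{-|\tau t|})$. By Poisson summation, $K^\hi=K-K^\lo$ is the periodization in $y$ of a function independent of $\rho$. The transform in $y$ of that function is a symbol of order $-1$ with bounds $O(e^{-|t|/10})$, and its singularity is that of $\pi^{-1}e^{-t}\log(-t-iy)$. With $\Theta=Ce^{-|t|/10}(1+|y|)^{-2}$ we therefore have
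\begin{equation}\label{hi}
\begin{gathered}
|K^\hi|\le\Theta\log\bigl(2+|t+iy|^{-1}\bigr),\qquad |\partial_y\Re K^\hi|\le\Theta\,\bigl(1+P_{|y|}(t)\bigr),\\
\operatorname{Var}_Y\Im K^\hi(t,\cdot)\le Ce^{-|t|/10}.
\end{gathered}
\end{equation}

Let $\mu\ne0$ be a finite positive measure on $\R\times Y$, and let $\lambda$ be its projection on $\R$. Define
\begin{gather*}
\nu_x=\int e_1(x-x')\,\mu(dx',\cdot),\qquad n(x)=\nu_x(Y),\qquad N=e_1*n,\\
\nu_m(x)=\int e^{-i\xi y}\nu_x(dy),\qquad V=K*\mu,\qquad M(x)=\int_Y|\Re V(x,y)|\,dy .
\end{gather*}
Let $\chi_R$ have transform $(1+R^2\omega^2)^{-2}$, so that $\chi_R(t)=(R+|t|)e^{-|t|/R}/4R^2$. Put
\[
\chi=(1-\ep_0)\chi_L+\ep_0\chi_{4\rho/\sigma},\qquad\psi=\chi*n,
\]
where the small constant $\ep_0=\ep_0(\sigma)$ is chosen in Lemma \ref{form}. We shall deduce Theorem \ref{main} from the following inequality.

\begin{theorem}\label{avg}
Let $q\ge q_0(\sigma)$ and $0\le\eta\le1$. If $M\ge M_0N-\eta\psi$ on $\R$, then
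\[
\int\psi\,(M-M_0N)\,dx\le\eta\|\psi\|^2 .
\]
\end{theorem}

The hypothesis of this theorem is in force until the end of its proof.

\begin{lemma}\label{apriori}
Each of $\lambda([x+t,x+t+1])$, $n(x+t)$, $N(x+t)$ and $\psi(x+t)$ is at most $Ce^{\sigma|t|/4\rho}\psi(x)$. There is a constant $c_0\in(0,\frac12)$ such that $N\le\psi/2$ off the set $X=\{n\ge c_0\psi\}$.
\end{lemma}

\begin{proof}
Let $\psi_1=\chi_{4\rho/\sigma}*n$. As $\psi\le\rho\psi_1$, the hypothesis and \eqref{Kb} give $N\le Ch*\lambda+C\psi_1$. Therefore
\[
h*\lambda\le Ch*N\le Ch*h*\lambda+Ch*\psi_1\le C\psi_1,
\]
and $N\le C\psi_1$. Since $n(x)\le CN(x+1)$ and $\psi_1(x+t)\le e^{\sigma|t|/4\rho}\psi_1(x)$, the first assertion follows. From $n(x-s)\le e^sn(x)$ for $s\ge0$ we get $N\le Tn+Ce^{-T/2}\psi$ for each $T>0$. This gives the second.
\end{proof}

We next measure the distance from $\mu$ to a uniform measure on a line. Let $\cW$ consist of the $q$ integers nearest to $\rho$, and set
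\[
E(t,y)=\sum_{m\in\cW}\frac{e^{-|\tau t|}}{\rho|\tau|}(1-\cos\xi y),\qquad
[F]=\iint F(x-x',y-y')\,d\mu\,d\mu .
\]
Let $E_s$ be the part of $E$ with $|\tau|\le s$, where $s\le\frac14$ is fixed. Summing a geometric series, and using partial summation over $|\tau|\ge1/|y|$, we find that
\begin{equation}\label{Elow}
E_s(t,y)\ge c_se^{-s|t|}\min(1,y^2),\qquad E_s(0,y)\ge\log|y|-C_s .
\end{equation}
Also $E(t+t',y)\le e^{|t'|/2}E(t,y)$. With $r(\omega)=\min(1,\rho^2\omega^2)$ we define
\begin{gather*}
\cR=\int r|\wh n|^2d\omega,\qquad \cR_0=\int\wh\chi\,r|\wh n|^2d\omega,\\
\cE_0=[E]+\rho\cR_0,\qquad\cE=\cE_0+\eta\|\psi\|^2,\qquad\cS=\cE/\rho+\cR .
\end{gather*}
Then $\|n-\psi\|^2\le C\cR$, and so $\int_{\R\setminus X}\psi^2\le C\cR$.

Let $B$ be real, even and bounded, and let $B^\vee$ have transform $B/(1+\omega^2)$. Plancherel's theorem gives
\begin{equation}\label{pair}
\int B\,\bigl(|\wh n|^2-|\wh\nu_m|^2\bigr)d\omega=\bigl[B^\vee(t)(1-\cos\xi y)\bigr].
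\end{equation}
If moreover $|B|\le b$, and $|B''|\le b\rho^2$ for $|\omega|\le1/\rho$, then
\begin{equation}\label{rad}
\int B|\wh n|^2d\omega=B(0)\|n\|^2+O(b\cR).
\end{equation}

For each $x$ we use two independent random points. The point $y_0\in Y$ has law $\nu_x/n(x)$, and is arbitrary if $n(x)=0$. The point $(x_*,y_*)$ has law $\chi(x-x_*)\nu_{x_*}(dy_*)dx_*/\psi(x)$. The expectations are written $\Eo$ and $\Es$. In an integral with respect to $\mu(dx',dy')$ or $\nu_x(dy')$ we write
\[
t=x-x',\qquad u=y'-y_0,\qquad y'-y_*=2\ell j+a\quad(j\in\Z,\ |j|\le q/2,\ |a|\le\ell).
\]
Let $\mu^*$ be obtained by moving each mass from $y'$ to $y'-a$ and multiplying it by $e^{-iqa/\rho}$. This multiplies its $m$th Fourier coefficient by $e^{i(\xi-q/\rho)a}$, where $|\xi-q/\rho|\le C|\tau|$. Put $V^*=K*\mu^*$ and $M^*=\int_Y|\Re V^*|\,dy$.

\begin{lemma}\label{lag}
For each function $\Gamma\ge0$ on $\R$ we have
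\begin{align}
\int_X\psi\,\Eo\int E(t,u)\,d\mu\,dx&\le C[E],\label{lag0}\\
\int\psi\,\Es\int\Gamma(t)\bigl(a^2+\rho^{-2}j^2\bigr)d\mu\,dx&\le C\cS\int(1+\rho^{-2}t^2)\Gamma(t)\,dt.\label{lag1}
\end{align}
\end{lemma}

\begin{proof}
On $X$ we have $\psi\Eo\le C\int d\nu_x$, and \eqref{lag0} follows. Next, $a^2+\rho^{-2}j^2$ is at most $C\sum_{m=q}^{q+1}(1-\cos\xi(y'-y_*))$. As $\chi$ varies slowly, it suffices to bound
\[
d(s)=\int\!\!\iint(1-\cos\xi(y-y'))\,\nu_x(dy)\nu_{x+s}(dy')\,dx=\int\cos\omega s\,\bigl(|\wh n|^2-|\wh\nu_m|^2\bigr)d\omega
\]
by $C(1+\rho^{-2}s^2)\cS$ for these two values of $m$. Let $k=\tau^2/(\tau^2+\omega^2)$. Then $1-\cos\omega s\le C(1+\rho^{-2}s^2)(1-k)$ and $d(0)\ge0$. So $d(s)$ is at most $C(1+\rho^{-2}s^2)$ times
\[
d(0)+\int(1-k)|\wh\nu_m|^2d\omega=\int k\bigl(|\wh n|^2-|\wh\nu_m|^2\bigr)d\omega+\int(1-k)|\wh n|^2d\omega .
\]
By \eqref{pair} this is at most $C[E]/\rho+C\cR$.
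\end{proof}

We shall often use the following remark. Let $I$ be a unit interval with right endpoint $x_I$. For $x\in I$ we have $\psi(x)\asymp\psi(x_I)$, and the law of $(x_*,y_*)$ is at most $C$ times its law at $x_I$. For $x\in I\cap X$ the law of $y_0$ is at most $C\nu_{x_I}/\psi(x_I)$. In upper bounds we may therefore integrate over $x\in I$ before taking expectations. Call a kernel $\gamma$ \emph{local} if $\int e^{|t|/10}|\gamma|^2dt\le C$. In terms that are linear or bilinear in $\mu$, a local kernel may thus be treated as if it were bounded by $Ce^{-|t|/20}$. We also record the inequality
\begin{equation}\label{cos}
|\cos(\theta+\theta')-\cos\theta|\le\ep(1-\cos\theta)+\theta'^2/\ep,\qquad0<\ep\le1 .
\end{equation}

\section{Estimates near a Lindel\"of function}

Divide $Y$ into arcs of length between $1$ and $2$, and let $\|f\|_*^2$ be the sum over the arcs of $\sup|f|^2$. The choice of arcs affects this only by a bounded factor. For trigonometric polynomials with $|\xi|\le2$, Bernstein's inequality gives $\|f\|_*\le C\|f\|_2$. Here $\|\cdot\|_p$ is the norm of $L^p(Y)$.

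\begin{lemma}\label{disp}
Let $b(x',y')$ be real with $|b|\le4$, let $I$ be a unit interval, and put $B=\int e^{-|x'-x_I|/20}b^2d\mu$. Then
\[
f(x,y)=\int\Re\{K^\hi(t,y-b)-K^\hi(t,y)\}\,d\mu
\]
satisfies $|f|\le f_1+f_2$ on $I\times Y$, where
\[
\int_I\|f_1\|_1dx\le CB,\qquad\int_I\|f_2\|_*^2dx\le C\psi(x_I)B+C\int_{|x-x_I|\le5}(n-\psi)^2dx .
\]
\end{lemma}

\begin{proof}
Integrate the bound for $\partial_y\Re K^\hi$ in \eqref{hi}. The term $\Theta$, the masses with $|x'-x_I|>3$, and the range $|y|>10$ contribute at most $C\int\Theta|b|\,d\mu$. By Cauchy's inequality this may be put into $f_2$. What remains is at most
\[
C\sum_\pm\int_0^4(P_{|y\pm s|}*\lambda_s)(x)\,ds,
\]
where $\lambda_s$ is the projection of the masses with $|b|>s$ and $|x'-x_I|\le3$. The range $||y|-s|<s/2$ goes into $f_1$, since its integral in $x$ and $y$ is at most $C\int s\lambda_s(\R)\,ds\le CB$. In the other range $P_{|y\pm s|}\le CP_{|y|}*P_s$, so the contribution is at most $C\cM F(x)$, where $F=\int_0^4P_s*\lambda_s\,ds$.

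Let $\gamma\ge0$ be a smooth cutoff that equals $1$ for $|x-x_I|\le3$ and vanishes for $|x-x_I|\ge5$. Since $P_{s+s'}\le2P_{2s}$ for $s'\le s$, we have
\[
\|F\|^2\le C\int_0^4sG(s)\,ds,\qquad G(s)=\int P_{2s}*(\gamma\lambda)\,d\lambda_s .
\]
Now $\lambda=n+n'$. So $\gamma\lambda$ is the sum of a function bounded by $C\psi(x_I)$ and the derivative of $w=\gamma(n-\psi)$. As $\|P_s*\lambda_s\|^2\le G(s)$, we obtain
\[
G(s)\le C\psi(x_I)\lambda_s(\R)+G(s)^{1/2}\|P_s*w'\| .
\]
Thus $G(s)\le C\psi(x_I)\lambda_s(\R)+\|P_s*w'\|^2$. Finally $\int_0^\infty s\|P_s*w'\|^2ds=\frac14\|w\|^2$, and the maximal theorem completes the proof.
\end{proof}

Let $\phi=\sgn\Re W$, an even function on $Y$, and define
\[
g(x)=M_0^{-1}\iint_Y\phi(y)\Re K(t,y)\,dy\,d\mu .
\]

\begin{lemma}\label{crude}
Let $0<\ep\le1$ and $F=\Re\{V-(1-\ep)V^*\}$. Then
\[
\int_X\psi\,\Es\bigl(\|F\|_1-\ep M_0g\bigr)^+dx\le C\ep(\cE_0+L\cR)+C(1-\ep)\ep^{-1}\cS .
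\]
\end{lemma}

\begin{proof}
Let $D=V-V^*$, and let $V_0$ be the value of $V$ when all masses are moved to $y'=y_0$. Write $W_0=W(\cdot-y_0)$ and $G=\ep(V-V_0)+(1-\ep)D$. Then
\[
F-\ep\psi\Re W_0=\ep\Re(V_0-\psi W_0)+\Re G .
\]
Suppose that the modulus of this function is at most $f_1+f_2$. The set where $|\Re W|<s$ meets each unit arc in measure at most $Cs$. Since $|F|=\phi F+2(\phi F)^-$ for any choice of signs $\phi$, it follows that
\begin{equation}\label{pin}
\|F\|_1\le\ep M_0g+\Bigl|\int_Y\phi(y-y_0)\Re G\,dy\Bigr|+2\|f_1\|_1+\frac{C\|f_2\|_*^2}{\ep\psi}.
\end{equation}
We estimate the contributions to \eqref{pin} in four groups.

\emph{The radial term.} The function $V_0-\psi W_0$ is obtained from $n$ by the multiplier $(1+i\omega)\wh K(\omega,y)-\wh\chi W(y)$. For $|\omega|\le1$, the squared $L^2(0,2\pi\rho)$ norms of this multiplier and of its derivative in $y$ are at most $C\min(\rho r,\,|\omega|^{-1}+\rho\wh\chi^2)$, by \eqref{K} and \eqref{Kb}. This is at most $Cr(\rho\wh\chi+L)$, and we apply Sobolev's inequality on each arc. For $\omega>1$, and for $\omega<-1$, the part coming from $\wh K$ is on each arc a Poisson integral of its values at one end, times $e^{iy}$. There we apply the maximal theorem. We obtain
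\begin{equation}\label{radial}
\int\|V_0-\psi W_0\|_*^2dx\le C(\rho\cR_0+L\cR),
\end{equation}
and put this term into $f_2$.

\emph{The kernel $K^\lo$.} By Lemma \ref{apriori}, $\int e^{-|\tau t|}d\mu\le C\psi/|\tau|$. Parseval's identity and Cauchy's inequality therefore give
\[
\|(V-V_0)^\lo\|_2^2\le C\psi\int E(t,u)\,d\mu,\qquad\|D^\lo\|_2^2\le C\psi\int\Gamma(t)a^2d\mu,
\]
where $\Gamma(t)=\rho^{-1}\sum_{m\in\cW}|\tau|e^{-|\tau t|}$. We put these terms into $f_2$. For $|\tau|\le\frac14$, the integral $\int_Y\phi\,e^{i\xi y}dy$ is real and $O(1/|\tau|)$, as one sees from the Fourier series of $\sgn\cos y$. So by \eqref{cos} the linear term in \eqref{pin} receives at most $C\int\{\ep E(t,u)+(1-\ep)\ep^{-1}\Gamma(t)a^2\}d\mu$. Lemma \ref{lag} now gives the required bounds.

\emph{The kernel $K^\hi$ and masses with $|u|\ge1$.} By \eqref{hi}, such a mass contributes to $\|\Re G\|_1$ at most a local kernel times $\ep+(1-\ep)|a|$. We put these terms into $f_1$, and bound their share of the linear term in the same way. Then we use $|a|\le\ep+a^2/\ep$, \eqref{Elow} and Lemma \ref{lag}.

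\emph{The kernel $K^\hi$ and masses with $|u|<1$.} For $V-V_0$ we apply Lemma \ref{disp} with $b=u$. In $D$ these masses are moved to at most two lines, and for each line we apply Lemma \ref{disp} with $b=a$. The factor $e^{-iqa/\rho}$ adds a function whose norm $\|\cdot\|_*$ is at most the integral of $|a|$ against a local kernel, and we put it into $f_2$.

For the linear term let $\Phi(t,u)=\int_Y\phi(y)K^\hi(t,y-u)\,dy$. Its real part is even in $u$ and its imaginary part is odd. The function $\phi$ has boundedly many jumps in each unit arc. So by \eqref{hi}, each of $|\Phi|$, $|\partial_u^2\Re\Phi|$ and $|\partial_u\Im\Phi|$ has integral over $x\in I$ at most $Ce^{-|x'-x_I|/20}$, uniformly in $u$. One mass contributes
\[
\ep\Re\{\Phi(t,u)-\Phi(t,0)\}+(1-\ep)\Re\{\Phi(t,u)-e^{-iqa/\rho}\Phi(t,u-a)\}.
\]
After integration over $I$, its modulus is therefore at most $Ce^{-|x'-x_I|/20}$ times $\ep u^2+(1-\ep)(|au|+a^2)$. We use $|au|\le\ep u^2+a^2/\ep$, sum over unit intervals, and conclude by \eqref{Elow} and Lemma \ref{lag}.
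\end{proof}

The next lemma uses the hypothesis of Theorem \ref{avg} pointwise.

\begin{lemma}\label{control}
We have $\cR\le C\cE/\rho$, and hence $\cS\le C\cE/\rho$.
\end{lemma}

\begin{proof}
By \eqref{K} and \eqref{Kb} we have $\wh g=\gamma\wh n$, where $\gamma(0)=1$, $|\gamma|\le C\min(1,1/\rho|\omega|)$, and the first two derivatives of $\gamma$ are $O(\rho)$ and $O(\rho^2)$ for $|\omega|\le1/\rho$. Consequently
\begin{equation}\label{gb}
\|g'\|^2\le C\rho^{-2}\cR,\qquad\|g-\psi\|^2\le C(\cR_0+L\cR/\rho),\qquad\Bigl|\int\psi(N-g)\Bigr|\le C\cR_0 .
\end{equation}
Put $Z=(\cE+L\cR)/\rho$. On $X$ we use $M_0(N-g)\le M-M_0g+\eta\psi$ and Lemma \ref{crude} with $\ep=1$. Off $X$ we have $N\le\psi/2$, so that $\psi(N-g)^+\le2(g-\psi)^2$. Hence $\int\psi(N-g)^+\le CZ$, and then \eqref{gb} gives $\int\psi|N-g|\le CZ$. As $|N-g|\le C\psi$, we also have $\|N-g\|^2\le CZ$.

By Lemma \ref{apriori}, $|N'|\le C\psi$ and $N''=\lambda-2N'-N\ge-C\psi$. So each point $x$ with $N'(x)\neq0$ is an endpoint of an interval of length $c|N'(x)|/\psi(x)\le1$ on which $N'$ keeps its sign and $|N'|\ge|N'(x)|/2$. Either $\cM g'(x)\ge|N'(x)|/100$, or else $\psi|N-g|\ge cN'(x)^2$ on a quarter of this interval. The weak maximal inequality gives, for each $s>0$,
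\[
\bigl|\{N'^2>s\}\bigr|\le\bigl|\{(100\,\cM g')^2>s\}\bigr|+C\bigl|\{\psi|N-g|>cs\}\bigr| .
\]
Integrating in $s$, we get $\|N'\|^2\le CZ+C\|g'\|^2\le CZ$.

Finally, $|\wh n|^2\le C(\omega^2|\wh N|^2+|\wh N-\wh g|^2)$ for $|\omega|\ge1/L$, while $\wh\chi\ge c$ for $|\omega|\le1/L$. Thus $\cR\le C\cR_0+CZ$. As $L=o(\rho)$, the lemma follows.
\end{proof}

\section{Bounds for Hermitian forms}

For $m\in\cW$ let $F_m$ and $G_m$ be obtained from $\nu_m$ by the multipliers $\cot\ell(\tau+i\omega)$ and $\csc\ell(\tau+i\omega)$, and let $c_m=\cot\ell\tau$. With all sums taken over $\cW$, define
\begin{gather*}
Q_e=\frac1q\sum\bigl(|F_m|^2+|\nu_m|^2\bigr),\qquad Q_o=\frac1q\sum|G_m|^2,\qquad Q_1=\frac1q\sum\Re F_m\overline{\nu_m},\\
\Delta_m=\frac1q\bigl\{|F_m|^2-2c_m\Re F_m\overline{\nu_m}-|\nu_m|^2+(1+c_m^2)n^2\bigr\},\qquad\Delta=\sum\Delta_m .
\end{gather*}
Given $0<s\le\frac14$, let $\Delta'$ be the part of $\Delta$ with $|\tau|>s$. Throughout this section $z=e^{-2\pi|\omega|}$.

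\begin{lemma}\label{neg}
There is an even function $B$, independent of $\rho$, such that
\begin{itemize}
\item[(i)] $B^\vee(t)=O(e^{-|t|})$, and $\bigl(\frac{1+z^2}{1+z}-B\bigr)^\vee$ is positive everywhere;
\item[(ii)] $[B^\vee(t)(1-\cos\xi y)]\ge-C\cR$ for every $m$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $p$ be the integrable function with transform
\[
\frac{1+z^2}{1+z}-1=-\frac{z(1-z)}{1+z}=e^{-3\pi|\omega|}\operatorname{sech}\pi\omega-e^{-2\pi|\omega|}.
\]
Now $\operatorname{sech}\pi\omega$ is the transform of an even probability density of variance $\pi^2$. So Jensen's inequality gives
\[
p(t)\ge\frac3{10\pi^2+t^2}-\frac2{4\pi^2+t^2},
\]
which is at least $c/t^2$ for $|t|\ge10$. Put $B(\omega)=\frac12+\int_{-T}^Tp(t)\cos\omega t\,dt$, with $T\ge10$. Then (i) holds.

If $\omega_0$ is small and $T\ge1/\omega_0$, then for $|\omega|\le\omega_0$ we have
\[
B(0)-B(\omega)\ge-C\omega^2+c\omega^2(\omega_0^{-1}-10)\ge0 .
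\]
As $T\to\infty$ we have $B\to\frac12+\wh p$ uniformly, and $\wh p\le0=\wh p(0)$. Hence for a fixed large $T$ we have $B(0)>0$ and
\[
B\le B_1:=B(0)\frac{1+\omega^2}{1+\omega^2/4}
\]
on $\R$. Since $B_1^\vee\ge0$ and $0\le B_1-B\le C\min(1,\omega^2)$, the identity \eqref{pair} shows that the form in (ii) is at least $-\int(B_1-B)|\wh n|^2d\omega\ge-C\cR$.
\end{proof}

\begin{lemma}\label{form}
We have $\int\Delta\,dx\le C\cE$. For fixed $s$ and real $\vartheta=O(1)$,
\[
\int\bigl(2qA^2\psi^2+Q_e+Q_o+\Delta'+\vartheta Q_1\bigr)dx\le(4qA^2+\vartheta\cot\pi\alpha)\int\psi N\,dx-c\,\cE_0+o(\cE),
\]
where $c$ does not depend on $s$.
\end{lemma}

\begin{proof}
Let $\zeta=2\ell\tau\in[-\pi,\pi]$ and $H_m(\omega)=\cosh2\ell\omega-\cos\zeta$. By Plancherel's theorem, the integrals of $Q_e$, $Q_o$ and $Q_1$ have the form $q^{-1}\sum\int B_m|\wh\nu_m|^2d\omega$, with $B_m$ equal to
\[
2+\frac{2\cos\zeta}{H_m},\qquad\frac2{H_m},\qquad\frac{\sin\zeta}{H_m}
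\]
respectively. In the same way
\begin{equation}\label{Delta}
\int\Delta_m\,dx=\frac2q\int\Bigl(\frac{|\wh n|^2}{H_m(0)}-\frac{|\wh\nu_m|^2}{H_m}\Bigr)d\omega .
\end{equation}
The function $1/H_m$ is the transform of
\[
\frac{\sinh\bigl((\pi-|\zeta|)t/2\ell\bigr)}{2\ell\,\sin|\zeta|\,\sinh(\pi t/2\ell)} .
\]
Hence $p_m=(1/H_m)^\vee$ is positive. It is comparable to $|\tau|^{-1}e^{-|\tau t|}$ for $|\tau|\le\frac14$, and it is $O(e^{-|t|/5})$ otherwise. The first assertion now follows from \eqref{Delta}, \eqref{pair}, \eqref{rad}, \eqref{Elow} and Lemma \ref{control}.

By \eqref{pair}, the integral in the second assertion equals its value with $n$ in place of every $\nu_m$, minus an angular part. In the angular part, $Q_o+\Delta'$ contributes the kernel $2q^{-1}\sum_{|\tau|\le s}p_m(t)(1-\cos\xi y)$, which is nonnegative. So the angular part is at least $[\Gamma]$, where
\[
\Gamma(t,y)=\frac1q\sum\bigl\{e^{-|t|}+(2\cos\zeta+\vartheta\sin\zeta)p_m(t)\bigr\}(1-\cos\xi y).
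\]

\emph{The angular part.} Let $\xi_1\in\rho^{-1}\Z$ be nearest to $\frac12$. We claim that for large $q$, and all $t$ and $y$,
\begin{equation}\label{claim}
\Gamma(t,y)-B^\vee(t)(1-\cos\xi_1y)\ge cE(t,y).
\end{equation}
By Lemma \ref{neg} this implies $[\Gamma]\ge c[E]-C\cR$.

Choose $s_1\le\frac15$ so that $2\cos\zeta+\vartheta\sin\zeta\ge1$ for $|\tau|\le s_1$. These terms of $\Gamma$ sum to at least $cE_{s_1}$. The other terms on the left of \eqref{claim}, and also $E-E_{s_1}$, sum to $O(e^{-s_1|t|}\min(1,y^2))$. If the claim fails, there is a sequence with $q\to\infty$ along which the left side divided by $E$ has upper limit at most $0$. Along it
\[
E_{s_1}(t,y)\le Ce^{-s_1|t|}\min(1,y^2).
\]
By \eqref{Elow}, applied with $s_1/2$, both $t$ and $|y|$ remain bounded, and we may assume that they and $\vartheta$ converge. If the limit of $y$ is $0$ or lies outside $2\pi\Z$, then $E_{s_1}\ge c\min(1,y^2)\log\rho$, which is impossible. So $y\to2\pi j$ for an integer $j\ne0$, and we may take $j>0$. Since $E$ stays bounded, the left side of \eqref{claim} has upper limit at most $0$.

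The terms with small $|\tau|$ are nonnegative. So the lower limit of the Riemann sum $\Gamma$ is at least the corresponding integral over $\zeta\in[-\pi,\pi]$. In that integral $1-\cos\xi y$ becomes $1-\cos j\zeta$, and the odd term $\vartheta\sin\zeta$ drops out. Using
\[
\frac1{2\pi}\int_{-\pi}^\pi\frac{\cos j\zeta\,d\zeta}{\cosh2\pi\omega-\cos\zeta}=\frac{z^j}{\sinh2\pi|\omega|},
\]
we find that the integral equals $2b_j^\vee(t)$, where $b_j=(1+z^2)(1-z^j)/(1-z^2)$. Now
\[
b_j=\begin{cases}(1+z^2)(1+z^2+\dots+z^{j-2})&\text{if $j$ is even},\\[2pt]
\frac{1+z^2}{1+z}+(1+z^2)(z+z^3+\dots+z^{j-2})&\text{if $j$ is odd},\end{cases}
\]
where the last sum is empty for $j=1$. We have $(z^k)^\vee>0$ for all $k\ge0$. Also $1-\cos\xi_1y$ tends to $0$ for even $j$ and to $2$ for odd $j$. By Lemma \ref{neg}(i), the left side of \eqref{claim} has a positive lower limit. This contradiction proves \eqref{claim}.

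\emph{The radial part.} Replace every $\nu_m$ by $n$, and subtract $(4qA^2+\vartheta\cot\pi\alpha)\int\psi N$. The partial fraction identities
\[
\frac1q\sum\csc^2\ell\tau=qA^2,\qquad\frac1q\sum c_m=\cot\pi\alpha,
\]
together with \eqref{rad}, show that the result is
\[
2qA^2\int\bigl(\wh\chi^2-2\wh\chi+k\bigr)|\wh n|^2d\omega+O_s(\cR\log\rho),\qquad
k=\frac1{q^2A^2}\sum\frac{\cosh2\ell\omega+1}{H_m}.
\]
Here $k(0)=1$ and each term of $k$ is nonincreasing in $|\omega|$. The term $m=q$ shows that $1-k\ge cr$, with $c$ independent of $\ep_0$. Also $k\le C/\rho\min(|\omega|,1)$.

For $|\omega|\le\ep_0/L$ we have $1-\wh\chi\le C\ep_0r$, with $C$ independent of $\ep_0$. We choose $\ep_0$ so small that $(1-\wh\chi)^2-(1-k)\le-cr$ in this range. For $|\omega|>\ep_0/L$ we have $r=1$ and $\wh\chi^2-2\wh\chi+k\le CL/\rho-\wh\chi$. So the radial part is at most $-c\rho\cR_0+C_sL\cR$. By Lemma \ref{control}, $L\cR=o(\cE)$.
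\end{proof}

Let $Q^*$ denote the expression $Q$ formed with $\mu^*$ in place of $\mu$. The function $n$ is left unchanged.

\begin{lemma}\label{snap}
If $Q$ is one of $Q_e,Q_o,Q_1,\Delta,\Delta'$ and $0<\ep\le1$, then
\[
\int\Es|Q^*-Q|\,dx\le C\ep\cE+C\ep^{-1}\cS .
\]
\end{lemma}

\begin{proof}
The functions $F_m$ and $G_m$ are convolutions of the $m$th Fourier coefficient of $\mu$ with real kernels. Each kernel is $\ell^{-1}e_1*e_\tau$ plus a local kernel, because the remaining transform is analytic and $O(1/(1+|\omega|))$ for $|\Im\omega|\le\frac14$. Apart from multiples of $n^2$, the form $Q$ is therefore a sum over $m$ of a bounded number of terms
\[
\frac1q\iint\gamma_1(x-x')\gamma_2(x-x'')\cos\xi(y'-y'')\,d\mu\,d\mu .
\]
Here each $\gamma_i$ is $O(|e_\tau|)$ plus a local kernel, except that one of them may be $c_me_1$, with $c_m=O(1/|\tau|)$. Passing to $\mu^*$ changes the argument of the cosine by $O(|\tau|(|a'|+|a''|))$, where $a',a''$ are the displacements of the two masses. We apply \eqref{cos}.

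The integral of $|\gamma_1(x-x')\gamma_2(x-x'')|$ in $x$ is $O(|\tau|^{-1}e^{-|\tau||x'-x''|})$ for $|\tau|\le\frac1{40}$, and $O(e^{-|x'-x''|/50})$ otherwise. So by \eqref{Elow} the first term of \eqref{cos} contributes $O(\ep[E])$. In the second term we integrate out the mass whose displacement does not appear, which gives a factor $O(\psi/|\tau|)$. Then \eqref{lag1} bounds the contribution of each $m$ by $C\ep^{-1}\cS/q$.
\end{proof}

\section{Majorants with equally spaced nodes}

The purpose of this section is to prove the following bound.

\begin{theorem}\label{ideal}
We have $\int\psi\,(\Es M^*-M_0N)\,dx\le-c\,\cE_0+o(\cE)$.
\end{theorem}

Given $y_*$, define the nodes $\theta_k=y_*+k\ell$, for $k\in\Z/2q\Z$, and let $V_{k\pm}(x)=V^*(x,\theta_k\pm0)$. The measure $\mu^*$ lives on the even nodes. So $V_{k+}=V_{k-}$ for odd $k$. For even $k$ we have $V_{k+}-V_{k-}=-2is_k$, where $s_k$ is the integral of $e^{-iqa/\rho}d\nu_x$ over the points moved to $\theta_k$.

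Between two nodes, \eqref{K} gives $\wh{V^*}(\omega,\theta_k+y)=e^{(i-\omega)y}\wh V_{k+}(\omega)$. We interpolate the exponential at the two nodes:
\[
e^{-\omega y}=\wh\Pi_y(\omega)+\wh\Pi_{\ell-y}(\omega)e^{-\omega\ell},\qquad\wh\Pi_y(\omega)=\frac{\sinh\omega(\ell-y)}{\sinh\omega\ell}.
\]
The Poisson kernel $\Pi_y$ of the strip is even, nonnegative and exponentially decaying, and has mass $1-y/\ell$. Superposing in $\omega$, we obtain the majorant
\begin{equation}\label{maj}
|\Re V^*(\cdot,\theta_k+y)|\le\Pi_y*|\Re e^{iy}V_{k+}|+\Pi_{\ell-y}*|\Re e^{-i(\ell-y)}V_{(k+1)-}| .
\end{equation}
It is an equality for the function $W(y-y_*)$. For a weight $\beta$ put
\[
\cJ(\beta)=\sum_{k,\pm}\int\beta(y)\,|\Re e^{\pm iy}V_{k\pm}|\,dy .
\]
We multiply \eqref{maj} by $\chi(x-x_*)$ and integrate. This gives
\begin{equation}\label{int}
\int\psi\,\Es M^*dx\le\int\psi\,\Es\cJ(\beta_x)\,dx,\qquad\beta_x(y)=\frac{(\Pi_y*\chi)(x-x_*)}{\chi(x-x_*)}\quad(0\le y\le\ell).
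\end{equation}
As $|\chi''|\le L^{-2}\chi$, we have $\beta_x=1-y/\ell+O(L^{-2})$.

The integrand of $\cJ$ has period $\pi$. Write the $\pi$-periodization of $(1-y/\ell)1_{[0,\ell]}$ as $\ell/2\pi+\beta_0+\beta_1$, with $\beta_0$ even and $\beta_1$ odd. The even part is constant except within $\ell-\pi=O(1/\rho)$ of $\pi\Z$. Hence
\[
\sup|\beta_0|=O(\rho^{-1}),\qquad\int_0^\pi|\beta_0|=O(\rho^{-2}),\qquad\ell/2\pi+|\beta_1|\le1+O(\rho^{-1}).
\]
With $\cT(U)=\int_0^\pi\beta_1(y)|\Re e^{iy}U|\,dy$ we obtain $\cJ(\beta_x)=\cJ_1+\cJ(\beta')$, where
\[
\cJ_1=\frac\ell\pi\sum_{k,\pm}|V_{k\pm}|+\sum_{k\text{ even}}\{\cT(V_{k+})-\cT(V_{k-})\}
\]
and $\beta'=\beta_01_{[0,\pi]}+(\beta_x-1+y/\ell)1_{[0,\ell]}$. Thus $\sup|\beta'|\le C/\rho$ and $\int|\beta'|\le CL^{-2}$.

For $|R|=A$ let $\phi_R(y)=\sgn\Re e^{iy}R$, and let $\cT_R(U)=\int_0^\pi\beta_1\phi_R\Re e^{iy}U\,dy$ be the linearization of $\cT$ at $R$. The integrand in
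\begin{equation}\label{breg}
\int_0^\pi\bigl(|\Re e^{iy}U|-\phi_R\Re e^{iy}U\bigr)dy=2|U|-\frac{2\Re U\overline R}A\le\frac{|U-\psi R|^2}{\psi A}
\end{equation}
is nonnegative. We have $W(\pm0)=\cot\pi\alpha\mp i$. Since $\beta_1$ is odd, there are bounded real numbers $t_1,t_2$ such that $\cT_{W(\pm0)}(U)=\pm t_1\Re U+t_2\Im U$. Equality in \eqref{maj} for $W$ shows that
\begin{equation}\label{M0}
M_0=4\rho A+2t_1\cot\pi\alpha-2t_2+M_1,
\end{equation}
where $M_1=O(1/\rho)$ is the value of $\cJ(\beta_01_{[0,\pi]})$ for $W(y-y_*)$.

\begin{lemma}\label{small}
We have $\int\psi\,\Es\cJ(\beta')\,dx=M_1\int\psi N\,dx+o(\cE)$.
\end{lemma}

\begin{proof}
First move all masses of $\mu^*$ to the node $y_*$, keeping their complex weights. A shift by $2\ell$ multiplies the $m$th coefficient of $K^\lo$ by $1+O(|\tau|)$. So moving a unit mass by $2\ell j$ changes the numbers $V_{k\pm}$ in $\ell^1$ norm by at most $|j|\Gamma(t)$. Here, by Cauchy's inequality, $\Gamma$ is a local kernel plus $C(\sum_{m\in\cW}\tau^2e^{-2|\tau t|})^{1/2}$. We have $\int(1+\rho^{-2}t^2)\Gamma\le C\rho^{1/2}$ and $|j|\le j^2$. By \eqref{lag1} the cost is at most $CL^{-2}\rho^{5/2}\cS=C\rho^{9/10}\cS=o(\cE)$.

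Next linearize $\cJ(\beta')$ at $\psi W(\cdot-y_*)$ by means of \eqref{breg}. The $\ell^2$ norm $\Gamma_1(t)$ of the values of $K$ at the nodes also satisfies $\int(1+\rho^{-2}t^2)\Gamma_1\le C\rho^{1/2}$. So by \eqref{radial}, Cauchy's inequality and \eqref{lag1}, the error is at most $C\sup|\beta'|\cdot\rho\cS\le C\cS$.

The linear term is invariant under reflection in $y_*$, and hence involves only the real parts $\cos(qa/\rho)$ of the weights. Replacing these by $1$ costs $O(L^{-2}\rho\cS)$. What remains is a form of the type \eqref{rad}, with $B(0)=M_1$ and $b=O(\rho L^{-2})$. It equals $M_1\int\psi N+O(\cR)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ideal}]
Fix a small $\ep$, an integer $J>e^{1/\ep}$, and $s=\ep^2/J$. Call a term \emph{admissible} if the integral in $x$ of its expectation is at most $C\ep\cE+o(\cE)$. By Lemmas \ref{lag}, \ref{control}, \ref{form} and \ref{snap}, the terms
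\[
\ep\Delta^*,\qquad C_\ep(n-\psi)^2,\qquad C_\ep\psi\int a^2d\nu_x
\]
are admissible. So are $\psi\,\nu_x\{|u|\ge J\}$ and $\ep\psi\,\nu_x\{|u|\ge1\}$. For these we use \eqref{Elow} on $X$, and the bound $C\psi^2$ off $X$.

Summing \eqref{K} over residue classes modulo $q$, we find that for even $k$
\begin{equation}\label{nodes}
V_{k\pm}=\frac1q\sum_{m\in\cW}(F_m^*\mp i\nu_m^*)e^{i\xi\theta_k},\qquad
V_{(k+1)\pm}=\frac1q\sum_{m\in\cW}G_m^*e^{i\xi\theta_{k+1}} .
\end{equation}
Hence $\frac12\sum_{k,\pm}|V_{k\pm}|^2=Q_e^*+Q_o^*$.

Let $\theta_{k_0}$ be the even node to which $y_0$ is moved, let $a_0$ be its displacement, and put $w_0=e^{-iqa_0/\rho}$ and $R_{k\pm}=W(\theta_k-\theta_{k_0}\pm0)$. The sequence $nw_0R_{k\pm}$ has an expansion like \eqref{nodes}, with coefficients $(c_m\mp i)nw_0e^{-i\xi\theta_{k_0}}$. Moreover $\Eo nw_0e^{-i\xi\theta_{k_0}}=\nu_m^*$. Therefore
\begin{equation}\label{dev}
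\Eo\,\frac12\sum_{k\text{ even}}\sum_\pm|V_{k\pm}-nw_0R_{k\pm}|^2=\Delta^*,
\end{equation}
and the frequency $m$ contributes exactly $\Delta_m^*$.

Call an even node \emph{near} if $|k-k_0|\le J$ modulo $2q$. At a near node we use the following consequence of \eqref{breg}, with $U=V_{k\pm}$ and $R=R_{k\pm}$:
\[
\psi\Bigl\{\frac\ell\pi|U|\pm\cT(U)\Bigr\}\le\frac\ell{2\pi A}\bigl(A^2\psi^2+|U|^2\bigr)\pm\psi\cT_R(U)+\frac{1+O(1/\rho)}{2A}|U-\psi R|^2 .
\]
At all other nodes we use $2A\psi|U|\le A^2\psi^2+|U|^2$. At the even ones we also use $|\cT(V_{k+})-\cT(V_{k-})|\le C|s_k|$. These terms are admissible, since they involve only masses with $|u|\ge J$.

Consider the terms $|U-\psi R|^2$ at the near nodes. We may replace $\psi R$ by $nw_0R$, at the cost of a factor $1+\ep$ and an admissible error. Now separate the frequencies with $|\tau|\le s$. By Cauchy's inequality their part, at any one node, has squared modulus at most $Cs$ times the sum over all even nodes. As $Js=\ep^2$, it follows from \eqref{dev} that the expectation of these terms is at most $(\ell/\pi A)\Delta'^*$ plus an admissible error.

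It remains to treat the linear terms $\sum_\pm\pm\cT_{R_{k\pm}}(V_{k\pm})$ at the near nodes. Put $U_0=\frac12(V_{k_0+}+V_{k_0-})$. The node $k_0$ contributes $2t_1\Re U_0-2t_2\Re s_{k_0}$. At another near node, $R_{k+}=R_{k-}$ is within $O(J/\rho)$ of $W(+0)$ or $W(-0)$, and $\cT_R$ is Lipschitz in $R$. So that node contributes
\[
-2t_2\Re s_k+O\bigl(|\Im s_k|+J|s_k|/\rho\bigr).
\]
A mass that is not moved to $\theta_{k_0}$ has $|u|\ge1$ or $|a|\ge1$. Using $|a|\le\ep+a^2/\ep$, we see that $\psi$ times the sum of the linear terms is $2t_1\psi\Re U_0-2t_2\psi n$, up to an admissible error.

Write $U_0=nw_0\cot\pi\alpha+U_1$. By \eqref{dev} we have $\Eo|U_1|^2\le\Delta^*$. By \eqref{nodes} we have $n\Eo\Re\overline{w_0}U_0=Q_1^*$, so that $n\Eo\Re\overline{w_0}U_1=Q_1^*-n^2\cot\pi\alpha$. Also
\[
\Re U_0=n\cot\pi\alpha+\Re\overline{w_0}U_1+O(|a_0U_1|+na_0^2).
\]
Hence $\psi\Eo\Re U_0=Q_1^*+(\psi n-n^2)\cot\pi\alpha$, up to an admissible error.

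We collect these estimates and remove the stars by Lemma \ref{snap}. By \eqref{rad}, the integrals of $\psi n$, $n^2$ and $\psi N$ differ by $O(\cR)$. With $\vartheta=2\pi At_1/\ell$ we obtain
\begin{multline*}
\int\psi\,\Es\cJ_1\,dx\le\frac\ell{\pi A}\int\bigl(2qA^2\psi^2+Q_e+Q_o+\Delta'+\vartheta Q_1\bigr)dx\\
-2t_2\int\psi N\,dx+C\ep\cE+o(\cE).
\end{multline*}
By Lemma \ref{form} and \eqref{M0}, this is at most $(M_0-M_1)\int\psi N-c\cE_0+C\ep\cE+o(\cE)$, with $c$ and $C$ independent of $\ep$. Since $\ep$ is arbitrary, the theorem follows from \eqref{int} and Lemma \ref{small}.
\end{proof}

\section{Proof of Theorem \ref{main}}

\begin{proof}[Proof of Theorem \ref{avg}]
Fix $0<\ep\le\frac12$, and let $F$ be as in Lemma \ref{crude}. Then
\[
M\le(1-\ep)M^*+\|F\|_1 .
\]
Off $X$ we use the crude bound $\|F\|_1+\ep M_0|g|\le C(\ep\rho+\rho^{1/2})\psi$. It follows from \eqref{Kb}, \eqref{hi} and the estimate for $\|D^\lo\|_2$ in the proof of Lemma \ref{crude}. Together with Lemmas \ref{crude} and \ref{control} and \eqref{gb}, it gives
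\[
\int\psi\,\Es\|F\|_1\,dx\le\ep M_0\int\psi N\,dx+C\ep\cE+o(\cE).
\]
By Theorem \ref{ideal},
\[
\int\psi(M-M_0N)\,dx\le-\tfrac12c\,\cE_0+(C\ep+o(1))(\cE_0+\eta\|\psi\|^2).
\]
We choose $\ep$ small, and then $q$ large.
\end{proof}

Now let $f$ be as in Theorem \ref{main}, and suppose that $\Lambda(f)<\Lambda_\rho$. Let $m_1(r)$ be the mean of $\bigl|\log|f|\bigr|$ on the circle $|z|=r$. By Jensen's formula, $2T(r,f)=m_1(r)+N(r,0,f)+O(1)$. Hence there is $\gamma>0$ such that
\begin{equation}\label{contra}
2m_1(r)\ge(M_0+\gamma)N(r,0,f)
\end{equation}
for all large $r$.

Since $\rho\notin\Z$, the function $N(r,0,f)$ has order $\rho$. By Valiron's theorem on proximate orders \cite[section 7.4]{BGT}, there is a regularly varying function $R$ of index $\rho$ with $\limsup N(r,0,f)/R(r)=1$. Choose $r_k\to\infty$ along which the ratio tends to $1$. Write the nonzero zeros of $f$ as $r_ke^{(x_l+iy_l)/\rho}$, and put
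\[
\mu_k=\frac1{\rho R(r_k)}\sum_le^{-x_l}\delta_{(x_l,y_l)} .
\]
Let $N_k$ and $M_k$ be the corresponding functions of section 2. By Hadamard's factorization theorem, and since $r^q=o(R(r))$, for each fixed $x$ and $r=r_ke^{x/\rho}$ we have
\[
N_k(x)=\frac{e^{-x}N(r,0,f)}{R(r_k)}+o(1),\qquad M_k(x)=\frac{2e^{-x}m_1(r)}{R(r_k)}+o(1)
\]
as $k\to\infty$. Potter's bounds \cite[Theorem 1.5.6]{BGT} give $N_k(x)=O(e^{\sigma|x|/4\rho})$, uniformly in $k$. So a subsequence of $\mu_k$ converges vaguely to a measure $\mu_\infty$. Translation of $\Re K$ is continuous into $L^1(Y)$, and we have the decay \eqref{Kb}. Hence $N_k$ and $M_k$ converge pointwise along the subsequence. By \eqref{contra} the limits satisfy
\[
N_\infty\le1,\qquad N_\infty(0)=1,\qquad M_\infty\ge(M_0+\gamma)N_\infty .
\]

The order $\rho$ is now fixed. For small $\ep>0$ the measure $\mu=e^{-\ep|x|}\mu_\infty$ is finite and nonzero. By \eqref{Kb}, its functions $M$ and $N$ differ from $e^{-\ep|x|}M_\infty$ and $e^{-\ep|x|}N_\infty$ by at most
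\[
C_\rho\ep\int e^{-\sigma|t|/2\rho}d\mu\le C_\rho\ep\psi .
\]
Thus $M\ge(M_0+\gamma)N-\eta\psi$, where $\eta=O(\ep)$. Theorem \ref{avg} gives $\gamma\int\psi N\le2\eta\|\psi\|^2$. On the other hand $\|\psi\|^2\le C_\rho\int\psi N$, because $\wh\chi\le C_\rho/(1+\omega^2)$. For small $\ep$ this is a contradiction, and (i) is proved.

For (ii), let $a_1,\dots,a_p$ be distinct complex numbers. As $f$ is entire of finite order, the lemma on the logarithmic derivative gives the standard estimates \cite{H}
\[
\sum_{i=1}^pm(r,a_i,f)\le m(r,0,f')+O(\log r),\qquad T(r,f')\le T(r,f)+O(\log r).
\]
Hence $\sum_i\delta(a_i,f)\le\delta(0,f')=1-\Lambda(f')$. The derivative $f'$ also has order $\rho$, so (ii) follows from (i).

Finally, \eqref{conj} says that $\Lambda(f_\rho)=\Lambda_\rho$, and hence $\delta(0,f_\rho)=1-\Lambda_\rho$. This proves (iii). \qed

\begin{thebibliography}{99}

\bibitem{BGT}
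N.~H.~Bingham, C.~M.~Goldie and J.~L.~Teugels,
\newblock {\em Regular Variation}, Cambridge University Press, 1987.

\bibitem{CV}
E.~Carneiro and J.~D.~Vaaler,
\newblock Some extremal functions in Fourier analysis, II,
\newblock Trans. Amer. Math. Soc. 362, (2010), 5803--5843.

\bibitem{EF}
A.~Edrei and W.~H.~J.~Fuchs,
\newblock The deficiencies of meromorphic functions of order less than one,
\newblock Duke Math. J. 27, (1960), 233--249.

\bibitem{EL}
A.~Eremenko and J.~K.~Langley,
\newblock Meromorphic functions of one complex variable. A survey,
\newblock appendix to A.~A.~Goldberg and I.~V.~Ostrovskii, {\em Value Distribution of Meromorphic Functions}, Amer. Math. Soc., 2008.

\bibitem{GV}
S.~W.~Graham and J.~D.~Vaaler,
\newblock A class of extremal functions for the Fourier transform,
\newblock Trans. Amer. Math. Soc. 265, (1981), 283--302.

\bibitem{H}
W.~K.~Hayman,
\newblock {\em Meromorphic Functions}, Clarendon Press, Oxford, 1964.

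\bibitem{HL}
W.~K.~Hayman and E.~F.~Lingham,
\newblock {\em Research Problems in Function Theory}, new edition, arXiv:1809.07200.

\bibitem{HW}
S.~Hellerstein and J.~Williamson,
\newblock Entire functions with negative zeros and a problem of R.~Nevanlinna,
\newblock J. Analyse Math. 22, (1969), 233--267.

\bibitem{M}
J.~Miles,
\newblock On a problem of Nevanlinna,
\newblock Ann. Acad. Sci. Fenn. Math. 34, (2009), 69--108.

\bibitem{MS}
J.~Miles and D.~F.~Shea,
\newblock An extremal problem in value-distribution theory,
\newblock Quart. J. Math. Oxford (2) 24, (1973), 377--383.

\bibitem{N}
R.~Nevanlinna,
\newblock {\em Le th\'eor\`eme de Picard--Borel et la th\'eorie des fonctions m\'eromorphes}, Gauthier-Villars, Paris, 1929.

\bibitem{O}
M.~Ozawa,
\newblock A method to a problem of R.~Nevanlinna,
\newblock Kodai Math. J. 8, (1985), 14--24.

\bibitem{P}
A.~Pfluger,
\newblock Zur Defektrelation ganzer Funktionen endlicher Ordnung,
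\newblock Comment. Math. Helv. 19, (1946), 91--104.

\end{thebibliography}
\end{document}
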